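\documentclass[11pt]{amsart}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Comm}{\operatorname{Comm}}

\title[Quasi-isometric rigidity of metabelian groups]{Quasi-isometric rigidity of finitely presented metabelian groups of transcendence degree at least two}
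\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the word metric of a split finitely presented metabelian group determines the group up to finite kernels and finite index, provided that its module has pure transcendence degree at least two and satisfies two non-degeneracy conditions. Every quasi-isometry of such a group is close to an isomorphism between subgroups of finite index. We deduce that every finitely generated metabelian group embeds in a finitely presented metabelian group which is rigid in this sense.
\end{abstract}

\maketitle

\section{Introduction}

Every finitely generated metabelian group is a subgroup of a finitely presented one, by Baumslag \cite{Baumslag} and Remeslennikov \cite{Remeslennikov}. In finite Pr\"ufer rank the larger group can be taken constructible \cite{BaumslagBieri}. Cleary and Mart\'inez-P\'erez \cite{CMP} proved that the latter embedding is often undistorted, by computing the word metric of a group $Q\ltimes B$ from the module $B$. We consider the converse problem of recovering the module from the metric.

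This problem goes back to Farb and Mosher \cite{FMproblems}. They asked whether metabelian groups are quasi-isometrically rigid, how the finitely presented non-polycyclic ones are classified up to quasi-isometry, and which solvable groups have an infinite dimensional group of quasi-isometries. There are rigidity and classification theorems for finitely presented non-polycyclic abelian-by-cyclic groups \cite{FM1,FM3}, for some analogues of higher rank \cite{TabackWhyte}, and for lattices in Sol and lamplighter groups \cite{EFW}. A recent preprint \cite{OpenAI} shows that the class of virtually polycyclic groups is rigid, while the class of solvable groups of finite rank is not \cite{LeBoudec}.

In all the metabelian groups just mentioned, the action on the module is by algebraic numbers or by algebraic functions of one variable. With more variables, quasi-isometries have been described for wreath products \cite{GT,BGT}, which are not finitely presented. We know of no such description for a finitely presented group. Our main result says that these groups are as rigid as the non-uniform lattices studied by Schwartz \cite{Schwartz}.

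For a prime ideal $\pp$ of $\Z Q$, let $K_\pp$ be the field of fractions of $\Z Q/\pp$. The {\sl transcendence degree} of $\pp$ is that of $K_\pp$ over its prime field.

\begin{theoremA}\label{main1}
Let $G=Q\ltimes B$ be finitely presented, with $Q$ free abelian and $B\neq0$ abelian. Assume that
\begin{itemize}
\item[i)] all the associated primes of the $\Z Q$-module $B$ have the same transcendence degree $\kappa\geq2$,
\item[ii)] no ring homomorphism $\Z Q/\Ann(B)\to\C$ maps $Q$ into the unit circle,
\item[iii)] no non-trivial element of $Q$ acts unipotently on $B$.
\end{itemize}
Let $H$ be any finitely generated group and $f:H\to G$ a quasi-isometry. Then there are a subgroup $H_1\leq H$ of finite index and a homomorphism $H_1\to G$, with finite kernel and image of finite index, at bounded distance from $f$.
\end{theoremA}

Thus a finitely generated metabelian group is quasi-isometric to $G$ if and only if it is commensurable with $G$. Moreover the group $\QI(G)$ of quasi-isometries modulo bounded distance is the abstract commensurator $\Comm(G)$, and in particular it is countable. We are not aware of an earlier infinite amenable group with this property.

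Condition ii) is the analogue of the hypothesis on eigenvalues of complex norm 1 in \cite{CMP}. It holds if $B$ is a torsion group, or if some element of $Q$ acts as multiplication by an integer $m\geq2$. So if $B$ is a domain of positive characteristic generated by a group of units $Q$, all that is required is finite presentability and Krull dimension at least two. Two examples are
$$\Z^4\ltimes\F_p\Big[x,y,\frac1{xy(1+x)(1+y)}\Big],\qquad \Z^5\ltimes\Z\Big[x,y,\frac1{2xy(1+x)(1+y)}\Big],$$
where the generators act as multiplication by the factors of the denominators. Remark \ref{sharp} shows that none of the hypotheses can be dropped, except possibly ii).

The geometric part of the proof is a description of quasi-flats, which does not need finite presentability.

\begin{theoremA}\label{main2}
Let $G=Q\ltimes B$ be finitely generated, with $Q\cong\Z^d$ and $B$ abelian. Assume that every associated prime of $B$ has transcendence degree at least two, and that condition ii) above holds. Then $G$ has finite index in a group $Q\ltimes B^+$ in which the image of every quasi-isometric embedding of $\Z^d$ is at finite Hausdorff distance from a unique left coset of $Q$. The distance is bounded in terms of the constants of the embedding.
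\end{theoremA}

For $F\wr\Z^d$ with $F$ finite and $d\geq2$, this is a case of a theorem of Genevois and Tessera \cite{GT}. We follow their plan of showing first that these cosets are preserved and then studying the induced permutation; the same scheme is used for horospheres in \cite{Schwartz}. Their proof passes to the groups defined by finite parts of an infinite presentation, which gives nothing when $G$ is finitely presented. Instead we regard a quasi-flat as a cycle of top dimension, as in \cite{BKS}. Over a box of side $n$ in $Q$ it has only polynomially many sheets, and an entropy inequality shows that such a sparse cycle is a sum of cosets.

Finally, rigid groups are plentiful enough to contain every finitely generated metabelian group.

\begin{theoremA}\label{main3}
Every finitely generated metabelian group $\Gamma$ embeds in a finitely presented metabelian group satisfying the conclusion of Theorem \ref{main1}. The embedding can be chosen undistorted if $\Gamma=Q\ltimes B$ is torsion-free of finite Pr\"ufer rank, $Q$ and $B$ are abelian, $Q$ acts semi-simply, and some element of $Q$ has no eigenvalue of complex norm 1.
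\end{theoremA}

We do not treat non-split groups. Our method also leaves open the following case, in which $\kappa=1$ and ii) fails.

\begin{question}{\rm Does the conclusion of Theorem \ref{main1} hold for Baumslag's group $\Z^2\ltimes\Z[x^{\pm1},(1+x)^{-1}]$?}
\end{question}

\section{Modules and word lengths}\label{preliminaries}

\begin{notation}
We write $Q$ multiplicatively, and also view it as the lattice $\Z^d\subseteq\R^d$ with the supremum norm $|\cdot|$. Put $\Lambda=\Z Q$ and fix a finite generating set $W=-W$ of the $\Lambda$-module $B$. The elements of $G$ are pairs $(u,q)\in B\times Q$, with
$$(u,q)(u',q')=(u+qu',qq').$$
We use the left invariant word metric given by $W$ and a basis of $Q$. Let $B(n)$ be the set of $b\in B$ such that $(b,1)$ has length at most $n$. If $(u,q)$ and $(u',q')$ are at distance at most $n$, then $u'-u\in qB(2n)$. The left cosets
$$L_u=\{(u,q)\mid q\in Q\},\qquad u\in B,$$
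are called {\sl leaves}.

When a quasi-isometric embedding is under discussion, a constant, finite set or subgroup is {\sl uniform} if it depends only on $G$ and on the constants of the embedding.
\end{notation}

Throughout Sections \ref{preliminaries} and \ref{flats} we assume the hypotheses of Theorem \ref{main2}, with $B\neq0$. We begin with a standard fact.

\begin{lemma}\label{filtration}
A finitely generated module $M$ over a commutative noetherian ring $R$ has a finite filtration in which each factor embeds in $R/\pp$ for some associated prime $\pp$ of $M$.
\end{lemma}
\begin{proof}
By primary decomposition, $M$ embeds in a finite direct sum of finitely generated modules, each having a single associated prime $\pp$, which is associated to $M$. Filter such a module by the annihilators of the powers of $\pp$. The factors are torsion-free over $R/\pp$, so they embed in free $R/\pp$-modules of finite rank. Filter these by coordinates, and intersect with $M$.
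\end{proof}

For an abelian group $A$ and a subgroup $\Pi\leq Q$, we regard the $\Z\Pi$-module $A[\Pi]=A\otimes\Z\Pi$ as the module of finitely supported functions $\Pi\to A$. An element of $\Z\Pi$ is {\sl primitive} if its coefficients have greatest common divisor 1. Primitive elements form a multiplicative set.

\begin{lemma}\label{plane}
There is a direct factor $\Pi\cong\Z^2$ of $Q$ such that the primitive elements of $\Z\Pi$ act injectively on $B$. Let $\bar B\supseteq B$ be the localization at these elements. Every finite subset of $\bar B$ lies in a $\Z\Pi$-submodule isomorphic to $A[\Pi]$, with $A$ finitely generated.
\end{lemma}
\begin{proof}
For each associated prime $\pp$ choose a transcendence basis of $K_\pp$ in the image of $Q$. Choose a real valuation $v_\pp$, trivial on the prime field, which takes rationally independent values on this basis. The finitely many bilinear maps $(x,y)\mapsto v_\pp(x)\wedge v_\pp(y)$ from $Q\times Q$ to $\bigwedge^2_\Q\R$ are non-zero, so there is a pair $(x,y)$ at which none of them vanishes. Then $x$ and $y$ are algebraically independent in every $K_\pp$. So is a basis of the direct factor $\Pi$ of rank two that contains them. Hence a primitive element lies in no associated prime, and acts injectively.

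In the localization $D$ of $\Z\Pi$, every element is an integer times a unit. So $D$ is a principal ideal domain, and its finitely generated modules have the form $A\otimes D$. Such a module contains $A[\Pi]$, and a given finite subset lies in $s^{-1}A[\Pi]$ for some primitive $s$.
\end{proof}

In particular no non-zero element of $B$ has a finite $Q$-orbit. It follows that distinct leaves are at infinite Hausdorff distance.

\begin{lemma}\label{saturation}
Let $B^+$ be the submodule of elements of $\bar B$ whose image in $\bar B/B$ has a finite $Q$-orbit. Then $B^+/B$ is finite.
\end{lemma}
\begin{proof}
An element of $B^+/B$ generates a submodule $M$ which is finitely generated over $\Z$ and on which $Q$ acts through a finite group. As $\Ann(B)$ kills $M$, a common eigenvector in $M\otimes\C$ would contradict ii). So $M$ is finite.

By Lemma \ref{filtration}, $\bar B/B$ has a finite filtration whose factors embed in modules $K_\pp/I$, with $I$ an ideal of $R=\Lambda/\pp$. It suffices to see that the sum of the finite submodules of $K_\pp/I$ is finite. If $w+I$ lies in one, then $Jw\subseteq R$ for an ideal $J$ of finite index in $R$. The normalization $R'$ of $R$ is a finite $R$-module of Krull dimension at least two. So $JR'$ lies in no prime of height one, and hence $w\in R'$. Since $R'/I$ is noetherian, the claim follows.
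\end{proof}

The module $B^+$ has the same annihilator and associated primes as $B$, and $(B^+)^+=B^+$. So all our hypotheses pass to $Q\ltimes B^+$, and {\sl until Section \ref{proofs} we assume that $B=B^+$}.

The next lemma plays the role of the logarithmic upper bound in \cite{CMP}. The relation used in its proof is familiar from the theory of expansive algebraic actions \cite{Schmidt}.

\begin{lemma}\label{log}
There is a constant $C$ with the following property. If $n,L\geq2$ and $b$ is a sum of at most $L$ elements $qw$ with $w\in W$ and $|q|\leq n$, then $(b,1)$ has length at most $C(n+\ln L)^{d+1}$.
\end{lemma}
\begin{proof}
Let $P_1,\ldots,P_k$ generate $\Ann(B)$, and put $P=\sum P_iP_i^*$, where $*$ is induced by inversion in $Q$. By ii), $P$ is strictly positive on the torus $\Hom(Q,S^1)$. Thus $1/P$ is smooth, so its Fourier coefficients, which are real, are absolutely summable. Approximating them, we find $P'\in\Q Q$ such that $1-PP'$ has $\ell^1$-norm at most $1/2$. Clearing denominators gives integers $m\geq1$ and $a_s$ with
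$$mb=\sum_sa_s\,sb\quad\text{for all }b\in B,\qquad \sum_s|a_s|\leq m/2.$$

In the given expression for $b$, divide each coefficient by $m$, rounding towards zero. Set the remainders aside and apply the relation to the rest. This at least halves the number of terms, and increases $n$ by a constant. After $O(\ln L)$ rounds nothing is left. In each round the part set aside has bounded coefficients and is supported in a cube of side $O(n+\ln L)$. A word which traverses that cube represents it, and has length $O((n+\ln L)^d)$.
\end{proof}

\section{Quasi-flats}\label{flats}

Let $f:\Z^d\to G$ be a quasi-isometric embedding, and write $f(z)=(u(z),h(z))$. Triangulate $\R^d$ periodically, with vertex set $\Z^d$, and extend $h$ affinely on simplices to a Lipschitz map $h:\R^d\to\R^d$. Extend $u$ by $u(z)=u(\lfloor z\rfloor)$.

\subsection{Sheets and degrees}
A {\sl sheet} over a non-empty bounded convex open set $U$ is a connected component of $h^{-1}(U)$.

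\begin{lemma}\label{sheets}
There is a uniform $C$ such that every sheet over a set of diameter at most $n$, with $n\geq2$, has diameter at most $Cn^{d+1}$.
\end{lemma}
\begin{proof}
Suppose that a sheet contains two points at distance $\ell\geq2$. Follow a polygonal path in the sheet from one of them until it first reaches distance $\ell$. Taking integer parts and deleting loops gives a chain of at most $(2\ell+3)^d$ lattice points, with steps of size 1. Along it, $h$ stays within $O(n)$ of a point of $Q$. By Lemma \ref{log}, the images under $f$ of its endpoints are at distance $O((n+\ln\ell)^{d+1})$. Hence $\ell=O((n+\ln\ell)^{d+1})$, and so $\ell=O(n^{d+1})$.
\end{proof}

A sheet $E$ over $U$ therefore maps properly to $U$, and has a Brouwer degree modulo two, $\deg E\in\F_2$. If $U'\subseteq U$, then
\begin{equation}\label{additive}
\deg E=\sum\deg E',
\end{equation}
where $E'$ runs over the sheets over $U'$ contained in $E$. By convexity, a simplex meets at most one sheet over $U'$. So the number of terms in (\ref{additive}) is bounded by a uniform polynomial in the diameter of $U$.

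The {\sl $R$-components} of a subset of $\R^d$ are the classes of the equivalence relation generated by $|z-z'|\leq R$. An $R$-component of the preimage of a bounded set lies in a sheet over a larger set, so it is bounded.

\begin{lemma}\label{odd}
For any $n,R>0$ there are an open simplex $U$ containing a cube of side $n$, and an $R$-component of $h^{-1}(U)$ whose sheets have odd total degree.
\end{lemma}
\begin{proof}
Triangulate the target $\R^d$ periodically, so coarsely that each open $d$-simplex contains a cube of side $n$. For a vertex $v$ let $\beta_v$ be its barycentric coordinate. Choose a point in each $R$-component of $\{\beta_v\circ h>0\}$, and let $e_v(z)$ be the point chosen in the component of $z$. The map
$$g(z)=\sum_v\beta_v(h(z))\,e_v(z)$$
is continuous and at bounded distance from the identity, so it is proper of degree one.

Take a point $y$ which lies in no affine subspace spanned by at most $d$ of the chosen points. The compact set $g^{-1}(y)$ is covered by finitely many disjoint open sets $D$, each of which meets it and is an $R$-component of $h^{-1}(U)$ for an open $d$-simplex $U$. On such a $D$ the relevant $e_v$ are constant. So there $g$ is $h$ followed by an affine map, which is invertible by the choice of $y$. The degree of $g$ is thus the sum, modulo two, of the degrees of the maps $h:D\to U$. One of these is odd.
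\end{proof}

\subsection{Decomposition over a slab}
Choose coordinates in which $\Pi=\Z^2\times\{0\}$, with basis $x,y$. We make the following uniform choices, in this order.
\begin{itemize}
\item[a)] A finite set $W_1\subseteq B$ such that $u(z')-u(z)\in qW_1$ whenever $|\lfloor z\rfloor-\lfloor z'\rfloor|\leq1$ and $q\in Q$ is within distance 1 of $h(z)$.
\item[b)] A $\Z\Pi$-submodule $F\cong A[\Pi]$ of $\bar B$ containing $W_1$, and an integer $r\geq1$ such that the elements of $W_1$ are supported in $[-r,r]^2$.
\item[c)] A finite set $W_2$ which generates the additive group $\sum eF_0$. Here $F_0$ consists of the elements of $F$ supported in $\{0\}\times[-r,r]$, and $e$ runs over the elements of $\{0\}\times\Z^{d-2}$ with $|e|\leq1$.
\item[d)] An integer $\rho>2r$ such that the sum of the groups
$$V_l=y^{l\rho}\,\Z[x^{\pm1}]W_2,\qquad l\in\Z,$$
is direct. It exists by Lemma \ref{plane} applied to $W_2$, since for large $\rho$ these groups consist of functions with disjoint supports.
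\end{itemize}

Let $N$ be a large integer. For $c=(i,j,t)\in\Z\times\Z\times\Z^{d-2}$ put $p_c=(i\rho,j\rho,t)\in Q$, and consider the {\sl slab}
$$\Omega_c=p_c+\big(0,(N+1)\rho\big)^2\times(-1,1)^{d-2}.$$
Finite sets will be identified with formal sums with coefficients in $\F_2$. They are added, and pushed forward along maps, modulo two.

\begin{proposition}\label{slab}
For a suitable uniform $N$, one can attach to each sheet $E$ over each $\Omega_c$ a finite set $\nu_c(E)\subseteq\bar B$ so that:
\begin{itemize}
\item[i)] $|\nu_c(E)|\equiv\deg E$ modulo two,
\item[ii)] there is a uniform finite set $W_3\subseteq\bar B$ with $\nu_c(E)\subseteq u(z)+p_cW_3$ for all $z\in E$,
\item[iii)] if $c$ and $c'$ differ by a standard basis vector, and $E^*$ is a sheet over the box $\Omega_c\cup\Omega_{c'}$, then
$$\sum_{E\subseteq E^*}\nu_c(E)=\sum_{E\subseteq E^*}\nu_{c'}(E),$$
the sums running over sheets over $\Omega_c$ and $\Omega_{c'}$ respectively.
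\end{itemize}
\end{proposition}
\begin{proof}
Let $c=(i,j,t)$ and fix $z_0\in E$. View $t$ as an element of $Q$, and identify $tF$ with $A[\Pi]$. By a), applied along polygonal paths, $u(z)-u(z_0)\in tF$ for all $z\in E$. So these differences are functions on $\Pi$. There are finitely many of them, and they are supported in a common finite set $I\subseteq\Pi$.

For $j<l\leq j+N$ define the {\sl horizontal strip} $S=\Z\times[l\rho-r,l\rho+r]$ in $\Pi$. Let $U_S$ be the set of points of $\Omega_c$ whose second coordinate lies in $(l\rho-1,l\rho+1)$. Define $N$ {\sl vertical strips}, and the corresponding open sets, in the same way. Distinct parallel strips are disjoint. By a) and b), the restriction of $u(z)-u(z_0)$ to $I\setminus S$ is constant as $z$ ranges over a sheet $E'\subseteq E$ over $U_S$. Call it $a(E')$, and put
$$\mu_S=\sum_{E'\subseteq E}(\deg E')\,[a(E')].$$

Let $S$ be horizontal and $T$ vertical. Then $\mu_S$ and $\mu_T$ have the same push-forward under restriction to $I\setminus(S\cup T)$. Indeed, by (\ref{additive}) both are given by the corresponding sum over the sheets in $E$ over $U_S\cap U_T$. Moreover $\sum_S|\mu_S|$ is bounded by a uniform polynomial in $N$. So for large $N$ we may apply Lemma \ref{gluing} below. It gives a set of functions $I\to A$, of polynomially bounded size, whose push-forward to $I\setminus S$ is $\mu_S$ for every strip $S$. Regard these functions as elements of $tF$, and add $u(z_0)$ to each of them. The result is $\nu_c(E)$.

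Push-forward preserves parity, so i) follows from (\ref{additive}).

For iii), note that the two slabs have at least $N-1$ horizontal levels $l$ in common. Fix one. The open sets attached to it in the two slabs have non-empty intersection $U$. By c), the group $tV_l$ contains all elements of $tF$ and of $t'F$ supported in the strip at level $l$, where $t'$ is the last entry of $c'$. Hence by (\ref{additive}) both sides of iii) push forward in $\bar B/tV_l$ to
$$\sum(\deg E')\,[u(E')+tV_l],$$
the sum running over the sheets in $E^*$ over $U$. So the difference of the two sides meets every coset of each of these $N-1$ groups $tV_l$ in an even number of points. Its size is bounded by a uniform polynomial in $N$. By d) and Lemma \ref{unique}, it is empty if $N$ is large. We now fix $N$.

Finally, by Lemma \ref{sheets} the elements $p_c^{-1}(u(z)-u(z_0))$, for $z\in E$, lie in a uniform finite subset of $F$. At each point of $\Pi$, a function provided by Lemma \ref{gluing} agrees with one of the functions $u(z)-u(z_0)$. This gives ii).
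\end{proof}

\subsection{Quasi-flats: final proof}

\begin{theorem}\label{flat}
The set $f(\Z^d)$ is at uniformly bounded Hausdorff distance from a leaf.
\end{theorem}
\begin{proof}
Suppose that $w\in\nu_c(E)\cap\nu_c(E')$, and let $z\in E$ and $z'\in E'$. By Proposition \ref{slab} ii), the points $f(\lfloor z\rfloor)$ and $f(\lfloor z'\rfloor)$ are uniformly close. So $|z-z'|\leq R$ for a uniform $R$. In particular, a given $w\in\bar B$ lies in $\nu_c(E)$ for only finitely many sheets $E$ over $\Omega_c$. Let $m_c(w)\in\F_2$ be the parity of their number. By Proposition \ref{slab} iii), $m_c(w)$ does not depend on $c$.

Lemma \ref{odd} gives an open simplex $U$ containing a slab $\Omega_c$, and an $R$-component $D$ of $h^{-1}(U)$ of odd degree. By (\ref{additive}) and Proposition \ref{slab} i), some $w$ belongs to an odd number of the sets $\nu_c(E)$ with $E\subseteq D$. By the choice of $R$, every sheet $E$ with $w\in\nu_c(E)$ lies in $D$. Thus $m_c(w)=1$ for this $c$, and hence for all $c$.

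So for each $c$ there is $z_c\in h^{-1}(\Omega_c)$ with $w\in u(z_c)+p_cW_3$. Then $p_c^{-1}w\in B+W_3$. The $p_c$ form a subgroup of finite index in $Q$, so $w\in B^+=B$. Now $(w,p_c)$ is uniformly close to $f(\lfloor z_c\rfloor)$, and therefore $L_w$ lies in a uniform neighbourhood of $f(\Z^d)$. Composing with a coarse inverse of $f$ gives a quasi-isometric embedding $\Z^d\cong L_w\to\Z^d$ with uniform constants. It is well known that the image of such a map is coarsely dense, with a bound depending only on those constants. This gives the other inclusion.
\end{proof}

\subsection{Technical lemmas}
Let $I$ be a finite set, $A$ any set and $\mu\subseteq A^I$ a finite set of functions. For $T\subseteq I$, call $a\in\mu$ {\sl $T$-isolated} if no other element of $\mu$ agrees with $a$ outside $T$. The following is a form of Shearer's inequality \cite{Shearer}.

\begin{lemma}\label{entropy}
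Let $T$ be a random subset of $I$ which contains each point with probability at most $\epsilon$. Let $a$ be a uniformly distributed element of $\mu\neq\emptyset$, independent of $T$. Then $a$ fails to be $T$-isolated with probability at most $\epsilon\log_2|\mu|$.
\end{lemma}
\begin{proof}
Order $I$, and let $\mathbf H$ denote entropy in bits. For fixed $T$, the probability in question is at most $\mathbf H(a|_T\mid a|_{I\setminus T})$. By the chain rule this is at most $\sum_{i\in T}\mathbf H(a(i)\mid a(j),\,j<i)$. Now average over $T$, and use that the same sum over all $i\in I$ equals $\log_2|\mu|$.
\end{proof}

\begin{lemma}\label{unique}
Let $V_1,\ldots,V_n$ be subgroups of an abelian group whose sum is direct. If a non-empty finite set $\nu$ meets every coset of every $V_l$ in an even number of points, then $|\nu|\geq2^n$.
\end{lemma}
\begin{proof}
Intersecting with a coset and translating, we may assume that $\nu\subseteq V_1\times\cdots\times V_n$. No element is $\{l\}$-isolated for any $l$. Apply Lemma \ref{entropy} with $T$ a random singleton.
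\end{proof}

The next lemma is the main step of this section. Its proof is a local correction argument, of the kind used to test products of codes \cite{BSS}.

\begin{lemma}\label{gluing}
Let $N\geq100$. Suppose that $I$ carries two families of $N$ pairwise disjoint subsets, called horizontal and vertical strips. For each strip $S$ let $\mu_S\subseteq A^{I\setminus S}$ be finite. Assume that
\begin{itemize}
\item[i)] for $S$ horizontal and $T$ vertical, $\mu_S$ and $\mu_T$ have the same push-forward, modulo two, in $A^{I\setminus(S\cup T)}$,
\item[ii)] $m=\sum_S|\mu_S|$ is at most $2^{N/200}$.
\end{itemize}
Then there is $\nu\subseteq A^I$, with $|\nu|\leq m$, whose push-forward in $A^{I\setminus S}$ is $\mu_S$ for every $S$. At each point of $I$, each element of $\nu$ agrees with an element of some $\mu_S$.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. We will glue two elements of the sets $\mu_S$ to a function $w\in A^I$ such that $w|_{I\setminus S}\in\mu_S$ for more than $N$ of the $2N$ strips. Adding the restrictions of $w$ to all the $\mu_S$, modulo two, preserves i) and decreases $m$. So this suffices.

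Put $\delta=(\log_2m)/N\leq1/200$. Let $S$ and $T$ belong to different families. Divide the elements of $\mu_S$ and $\mu_T$ into classes according to their restrictions to $I\setminus(S\cup T)$. If a class consists of one element $a\in\mu_S$ and one element $b\in\mu_T$, we write $b=a^T$ and $a=b^S$. By i), the two sides of a class have sizes of the same parity. So in any other class, at least half of the members are not alone on their side.

Choose $a$ uniformly in the disjoint union of the $\mu_S$, and let $S$ be its strip. Choose $T,T'$ in the other family and $S'$ in the family of $S$, uniformly and independently. By the last paragraph and Lemma \ref{entropy}, $a^T$ is undefined with probability at most $2\delta$. The partial map $(a,T)\mapsto(a^T,S)$ is injective. Hence $(a^T,S)$ takes each value with probability at most $1/(mN)$, and $a^T$ takes each value with probability at most $1/m$. The estimate can therefore be iterated, and the four elements
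$$b=a^T,\qquad c=b^{S'},\qquad b''=c^{T'},\qquad b'=a^{T'}$$
are all defined except with probability at most $8\delta$.

When they are defined, $b'$ and $b''$ are elements of $\mu_{T'}$ which agree outside $S\cup S'\cup T$. By the same injectivity, the law of $(b',S,S',T)$ is dominated by that of a uniformly distributed element together with three independent uniform strips from the appropriate families. So by Lemma \ref{entropy}, the probability that $b'$ is defined and not $(S\cup S'\cup T)$-isolated is at most $3\delta$. Call $(a;T,T',S')$ {\sl good} if the four elements are defined, $b'=b''$, $T\neq T'$ and $S\neq S'$. It fails to be good with probability at most
$$11\delta+2/N<1/8.$$

For a good quadruple, $b$ and $b'$ agree outside $T\cup T'\cup S$, through $a$, and outside $T\cup T'\cup S'$, through $c$. As $S\cap S'=\emptyset$, they agree outside $T\cup T'$. As $T\cap T'=\emptyset$, they are the restrictions of a unique $w\in A^I$, and $c$ is a restriction of $w$ too.

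Now choose two more independent strips, $T''$ in the family of $T$ and $S''$ in that of $S$. With probability greater than $1/2$, the quadruples
$$(a;T,T',S'),\quad(a;T,T'',S'),\quad(a;T',T'',S'),\quad(a;T,T',S'')$$
are all good. Fix $a,T,T',S'$ for which the conditional probability of this event exceeds $1/2$, and let $w$ be glued from $a^T$ and $a^{T'}$. For more than $N/2$ strips $T''$, the element $a^{T''}$ agrees with both $a^T$ and $a^{T'}$ on the common domains, so it is a restriction of $w$. For more than $N/2$ strips $S''$, the last quadruple shows that $w|_{I\setminus S''}\in\mu_{S''}$. Thus $w$ is as required.
\end{proof}

\section{Quasi-isometries}\label{qi}

In this section $G$ satisfies the hypotheses of Theorem \ref{main1}, and still $B=B^+$. We use the criterion of Bieri and Strebel \cite{BieriStrebel}: a finitely generated group $Q\ltimes B$ is finitely presented if and only if $B$ is {\sl tame}. This means that for every non-zero homomorphism $\chi:Q\to\R$ there is $\lambda\in\Lambda$, acting as the identity on $B$, whose support lies in $\{\chi>0\}$ or in $\{\chi<0\}$. Condition iii) says that $Q$ embeds in $\prod K_\pp^\times$, the product over the associated primes. In particular $Q$ acts faithfully on $B$.

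Let $f:G\to G$ be a quasi-isometry. Apply Theorem \ref{flat} to the restrictions of $f$, and of a coarse inverse, to the leaves. After moving $f$ a uniformly bounded distance, we get
$$f(u,q)=(\varphi(u),\alpha_u(q)),$$
where $\varphi$ is a permutation of $B$ and the $\alpha_u$ are quasi-isometries of $Q$ with uniform constants. Composing with a left translation, we assume that $\varphi(0)=0$ and $\alpha_0(1)=1$. There is a uniform $C$ such that, for all $u$, $q$ and $n\geq1$,
\begin{align}
\varphi(u+qB(n))&\subseteq\varphi(u)+\alpha_u(q)B(Cn),\label{forward}\\
\varphi(u)+\alpha_u(q)B(n)&\subseteq\varphi(u+qB(Cn)).\label{backward}
\end{align}
Indeed, the distance from $(u,q)$ to a leaf $L_{u'}$ is comparable with the distance from $f(u,q)$ to $L_{\varphi(u')}$.

\subsection{Neighbouring leaves}

\begin{proposition}\label{neighbours}
For $u\in B$, $a\in QW$ and $q\in Q$, the element $\alpha_u(q)^{-1}\alpha_{u+a}(q)$ lies in a uniform finite set.
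\end{proposition}
\begin{proof}
Put $s=\alpha_u(q)$ and $s'=\alpha_{u+a}(q)$. By iii), it suffices to show that for each associated prime $\pp$ the image of $s^{-1}s'$ in $K_\pp$ lies in a uniform finite set. By Nakayama's lemma there is a non-zero $\Lambda$-linear map $\psi:B\to K_\pp$. Take $w\in W$ with $\psi(w)\neq0$, and $t\in Q$ with transcendental image. The sums $\sum_{i<k}\epsilon_it^iw$ with $\epsilon_i\in\{0,1\}$ have length $O(k)$ and distinct images. So $|\psi(B(n))|$ grows exponentially with $n$.

Let $b_1\in B(n)$. By (\ref{backward}) there is $b\in qB(Cn)$ with $\varphi(u+b)=\varphi(u)+sb_1$. By (\ref{forward}) there is $b_2\in B(C^2n)$ with $\varphi(u+a+b)=\varphi(u+a)+s'b_2$. Put
$$e(b_1)=\varphi(u+a+b)-\varphi(u+b)=\big(\varphi(u+a)-\varphi(u)\big)+s'b_2-sb_1.$$
The first expression and (\ref{forward}) give $e(b_1)\in QB(C)$. So $\psi(e(b_1))$ is zero or lies in one of boundedly many cosets of the image of $Q$ in $K_\pp^\times$. By the second expression, it is an integer combination, with coefficients $O(n)$, of a list of $O(n^d)$ elements which does not depend on $b_1$. Lemma \ref{few} below shows that the number of values of $\psi(e(b_1))$ is bounded by a uniform polynomial in $n$.

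Hence, for a uniform $n$, there are $b_1,b_1^*\in B(n)$ with $\psi(b_1)\neq\psi(b_1^*)$ and $\psi(e(b_1))=\psi(e(b_1^*))$. Then
$$s\,\psi(b_1-b_1^*)=s'\,\psi(b_2-b_2^*)\neq0.$$
Both differences lie in a uniform finite set, so the result follows.
\end{proof}

\subsection{The permutation of the leaves is additive}

\begin{proposition}\label{affine}
The map $\varphi$ is additive, and every $\alpha_u$ is at uniformly bounded distance from $\alpha=\alpha_0$.
\end{proposition}
\begin{proof}
Let $a\in q_1W$, $b\in q_2W$ and $u\in B$, and consider
$$\Delta=\varphi(u+a+b)-\varphi(u+a)-\varphi(u+b)+\varphi(u).$$
Group the terms in pairs in the two possible ways. By (\ref{forward}) and Proposition \ref{neighbours}, we get $\Delta\in\alpha_u(q_1)B(n)\cap\alpha_u(q_2)B(n)$ for a uniform $n$. Write $\varphi(u)+\Delta=\varphi(u+c)$. Then (\ref{backward}) gives
$$c\in q_1B(Cn)\cap q_2B(Cn).$$
If $\Delta\neq0$, then $c\neq0$, so $q_1^{-1}q_2$ carries some non-zero element of $B(Cn)$ into $B(Cn)$. The elements of $Q$ which do so form a finite union $Z$ of cosets of stabilizers of non-zero elements. These stabilizers have infinite index in $Q$.

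So, for fixed $a\in q_1W$, the function $u\mapsto\varphi(u+a)-\varphi(u)$ is invariant under translation by every $b\in q_2W$ with $q_2\notin q_1Z$. By Lemma \ref{far} these elements generate the group $B$, and the function is constant. As the elements $a$ generate $B$ and $\varphi(0)=0$, the map $\varphi$ is additive.

Let $w\in W$. By (\ref{backward}), $\alpha(q)w=\varphi(qb)$ for some $b\in B(C)$. For any $u$, additivity and (\ref{forward}) give
$$\alpha(q)w=\varphi(u+qb)-\varphi(u)\in\alpha_u(q)B(C^2).$$
Thus $\alpha_u(q)^{-1}\alpha(q)$ maps $W$ into $B(C^2)$. Since $Q$ acts faithfully, only finitely many of its elements do so.
\end{proof}

\subsection{Quasi-isometries: final proof}

\begin{theorem}\label{commensuration}
There are a uniform subgroup $Q_2\leq Q$ of finite index and an injective homomorphism $\sigma:Q_2\to Q$ such that
$$(u,q)\mapsto(\varphi(u),\sigma(q))$$
is a homomorphism $Q_2\ltimes B\to G$ at uniformly bounded distance from $f$. The pair $(\varphi,\sigma)$ belongs to a uniform finite set.
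\end{theorem}
\begin{proof}
Let $s$ be a basis element of $Q$, regarded as an automorphism of $B$. By (\ref{forward}) and (\ref{backward}) with $u=0$, there is a uniform $n$ such that $\varphi^{-1}s\varphi$ belongs to
$$X=\{\theta\in\Hom_\Z(B,B)\mid\theta(qW)\subseteq qB(n)\text{ for all }q\in Q\}.$$
The group $Q$ acts on $X$ by $\theta^q=q^{-1}\theta q$. For $w\in W$, the function $\Phi_w(\theta)=\theta(w)$ on $X$ has finite image. If $\sum a_qq\in\Ann(B)$, then
$$\sum a_q\,q\,\Phi_w(\theta^q)=\theta\Big(\sum a_q\,qw\Big)=0.$$
By Lemma \ref{periodic}, all the $\Phi_w$ are invariant under a subgroup $Q_1$ of finite index, which is uniform because $X$ is. So $\theta^{eq}(w)=\theta^q(w)$ for $e\in Q_1$, $q\in Q$ and $w\in W$, which means that $\theta^e=\theta$. Therefore $Q_1$ commutes with $\varphi^{-1}Q\varphi$.

Equivalently, $q\mapsto\varphi q\varphi^{-1}$ is an injective homomorphism from $Q_1$ to $\Aut_\Lambda(B)$. The latter group contains $Q$ as a central subgroup. We have $\varphi^{-1}(W)\subseteq B(C)$ by (\ref{backward}), so by (\ref{forward}) the automorphism $\alpha(q)^{-1}\varphi q\varphi^{-1}$ maps $W$ into $B(C^2)$. It therefore belongs to a uniform finite subset of $\Aut_\Lambda(B)$. Hence the image of $Q_1$ in $\Aut_\Lambda(B)/Q$ has uniformly bounded order.

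So there is a uniform $Q_2\leq Q_1$ of finite index on which $\sigma(q)=\varphi q\varphi^{-1}$ takes values in $Q$, and $\alpha(q)^{-1}\sigma(q)$ is uniformly bounded. With Proposition \ref{affine}, this proves the first assertion.

The pair $(\varphi,\sigma)$ is determined by the values of $\sigma$ on a basis of $Q_2$ and of $\varphi$ on a finite generating set of the $\Z Q_2$-module $B$. These values are uniformly bounded, because $f$ fixes the identity.
\end{proof}

\subsection{Technical lemmas}

\begin{lemma}\label{few}
Let $K$ be a finitely generated field and $\Gamma\leq K^\times$ a finitely generated group. There is a constant $c$ such that, for all $D,L\geq2$ and $e_1,\ldots,e_D\in K$, each coset of $\Gamma$ contains at most $(DL)^c$ elements $\sum n_ie_i$ with $n_i\in\Z$ and $|n_i|\leq L$.
\end{lemma}
\begin{proof}
There are absolute values $|\cdot|_1,\ldots,|\cdot|_j$ on $K$ whose logarithms embed $\Gamma\otimes\R$ in $\R^j$. To see this, let $k$ be the algebraic closure of the prime field in $K$. Take the valuations along the prime divisors of a normal projective model of $K/k$. Finitely many are non-trivial on $\Gamma$, and their common kernel is $\Gamma\cap k$. If $k$ is a number field, add extensions to $K$ of the absolute values of $k$ that are non-trivial on $\Gamma\cap k$, and use the discreteness of the logarithmic embedding of $S$-units.

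So boundedly many elements of a coset of $\Gamma$ have their logarithms in a given unit cube. If the coset contains $m$ elements of the stated form, then for some $i$ their values under $\ln|\cdot|_i$ meet at least a constant times $m^{1/j}$ of the intervals $[n,n+1)$. Keeping every second of these intervals, we find $l\geq c_0m^{1/j}$ elements whose successive absolute values have ratio greater than 2. Their $2^l$ subset sums are distinct, so $2^l\leq(2lL+1)^D$. This bounds $l$, and hence $m$, by a power of $DL$.
\end{proof}

\begin{lemma}\label{far}
Let $Z\subseteq Q$ be a finite union of cosets of subgroups of infinite index. Then the sets $qW$ with $q\notin Z$ generate the additive group $B$.
\end{lemma}
\begin{proof}
There are non-zero homomorphisms $\chi_1,\ldots,\chi_k:Q\to\Z$ and an integer $R$ with $Z\subseteq\bigcup_i\{|\chi_i|\leq R\}$. We show by induction on $k$ that, for every $R$, the elements $qw$ with $w\in W$ and all $|\chi_i(q)|>R$ generate $B$. The case $k=0$ is clear.

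By tameness, after changing the sign of $\chi_k$ if necessary, some $\lambda\in\Lambda$ supported in $\{\chi_k\geq1\}$ acts as the identity. By induction, $B$ is generated by the $qw$ with $|\chi_i(q)|>R'$ for $i<k$, where $R'\geq R$ is as large as we wish. If such a generator has $|\chi_k(q)|\leq R$, rewrite it as $\lambda^{2R+1}qw$. For large $R'$, all the resulting terms have the required form.
\end{proof}

\begin{lemma}\label{periodic}
Let $Q$ act on a set $X$, and let $\Phi:X\to B$ have finite image. Assume that
\begin{equation}\label{recurrence}
\sum a_q\,q\,\Phi(\xi^q)=0\qquad\text{for all }\xi\in X\text{ and }\sum a_qq\in\Ann(B).
\end{equation}
Then there is a subgroup $Q_1\leq Q$ of finite index such that $\Phi(\xi^e)=\Phi(\xi)$ for all $\xi\in X$ and $e\in Q_1$.
\end{lemma}
\begin{proof}
We first prove the same statement for a function with values in $\Lambda/\pp$, where $\pp$ is an associated prime. Inside an algebraic closure of $K_\pp$, let $k$ be the algebraic closure of the prime field. The $k$-algebra generated by $\Lambda/\pp$ is the coordinate ring $k[Y]$ of an irreducible closed subvariety $Y$, of dimension $\kappa$, of the torus $\Hom(Q,k^\times)$. Let $V\supseteq Y$ be the zero set of $\Ann(B)$ in this torus. The minimal primes over $\Ann(B)$ are associated to $B$, so $\dim V\leq\kappa$ by i).

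Let $M\subseteq k^X$ be the $kQ$-module generated by the characteristic functions of the fibres of $\Phi$. Let $M_0$ be its largest finite dimensional submodule. Then $\Phi\in M\otimes_kk[Y]$, and (\ref{recurrence}) says that $\Phi$ is killed by the elements $\sum a_q\,q\otimes q$. We claim that $\Phi\in M_0\otimes k[Y]$.

Suppose not. The associated primes of $M/M_0$ define irreducible varieties of positive dimension. By Lemma \ref{filtration} there are one such variety $Z$ and a non-zero element of $k[Z]\otimes k[Y]$ killed by all the $\sum a_q\,q\otimes q$. This ring is a domain, so these functions vanish on $Z\times Y$. In other words, $ZY\subseteq V$. The closure of $ZY$ is then irreducible of dimension at most $\kappa$, so it equals $zY$ for every $z\in Z$.

The stabilizer of $Y$ in the torus therefore has positive dimension. So $Y$ contains a curve $\tau\mapsto y_0\tau^\chi$, with $\chi:Q\to\Z$ non-zero. Let $\lambda$ be the element given by tameness for $\chi$. Its restriction to the curve is a Laurent polynomial in $\tau$ with no constant term. But this restriction equals 1, as $\lambda-1\in\Ann(B)$. This contradiction proves the claim.

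Thus the translates $\xi\mapsto\Phi(\xi^q)$ span a finite dimensional $k$-space, and are distinguished by their values at finitely many points of $X$. These values lie in a finite set. So there are finitely many translates, as required.

For the general case take a filtration $(B_i)$ of $B$ as in Lemma \ref{filtration}, and argue by induction on the least $i$ with $\Phi(X)\subseteq B_i$. It suffices to show that each basis element of $Q$ has a non-trivial power fixing $\Phi$. By the first part it has a power $e$ such that $\Psi_e(\xi)=\Phi(\xi^e)-\Phi(\xi)$ takes values in $B_{i-1}$. The function $\Psi_e$ satisfies (\ref{recurrence}), so by induction it is invariant under a power $g$ of $e$. So is $\Psi_g$, which is a sum of translates of $\Psi_e$. Therefore
$$\Phi(\xi^{g^n})-\Phi(\xi)=n\Psi_g(\xi)\qquad\text{for all }n\geq1.$$
The left hand side stays in a finite set, so the finitely many values of $\Psi_g$ have finite order. For a suitable $n$ the right hand side vanishes identically.
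\end{proof}

\section{Proofs of the main results}\label{proofs}

\noindent{\sl Proof of Theorem \ref{main1}.}
By Lemma \ref{saturation} we may assume that $B=B^+$. Left translations define a homomorphism $G\to\QI(G)$, whose kernel consists of the elements with finitely many conjugates. If $(u,q)$ is such an element, then $(q-1)B$ is a finite submodule, so it is zero and $q=1$. Then $u$ has a finite orbit, so $u=0$. Hence we may regard $G$ as a subgroup of $\QI(G)$.

We may assume that $f(1)=1$, since composing a homomorphism with a left translation gives a map at bounded distance from a conjugate homomorphism. Let $\bar f$ be a coarse inverse of $f$ with $\bar f(1)=1$. For $h\in H$, the maps $f_h(g)=f(h\bar f(g))$ are quasi-isometries of $G$ with constants independent of $h$. They define a homomorphism $\eta:H\to\QI(G)$.

By Theorem \ref{commensuration}, there is a finite set $\mathcal A\subseteq\QI(G)$ such that
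$$\eta(h)=g_hA_h,\qquad g_h\in G,\quad A_h\in\mathcal A,$$
where $g_h$ is at bounded distance from $f_h(1)=f(h)$. So $\eta(H)$ meets finitely many cosets of $G$, and $H_1=\eta^{-1}(G)$ has finite index in $H$. For $h\in H_1$, the element $A_h$ lies in the finite subset $\mathcal A\cap G$ of $G$. Thus $\eta(h)$ is at bounded distance from $f(h)$. The homomorphism $\eta:H_1\to G$ is then a quasi-isometry, so its kernel is finite and its image has finite index.
\hfill$\square$

\bigskip

If $H$ is metabelian, then it is residually finite by a theorem of P.~Hall, and the kernel can be made trivial by shrinking $H_1$. Taking $H=G$ shows that $\Comm(G)\to\QI(G)$ is onto. It is also injective: if $g^{-1}A(g)$ takes finitely many values, then the commensuration $A$ fixes a subgroup of finite index. This justifies the consequences stated in the introduction.

\bigskip

\noindent{\sl Proof of Theorem \ref{main2}.}
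For $B=0$ this is the coarse surjectivity of quasi-isometric embeddings $\Z^d\to\Z^d$. Otherwise combine Lemma \ref{saturation} and Theorem \ref{flat}. Uniqueness was noted after Lemma \ref{plane}.
\hfill$\square$

\bigskip

\noindent{\sl Proof of Theorem \ref{main3}.}
By the Magnus embedding (see \cite{Baumslag}), we may assume that $\Gamma=Q\ltimes B$, with $Q$ a finitely generated abelian group and $B$ a finitely generated $\Z Q$-module. Write $Q=Q_{\rm tor}\times Q_0$ with $Q_0$ free abelian of rank $\kappa$. After multiplying $\Gamma$ by $\Z^2$, we have $\kappa\geq2$. Embed $B$ in a finite sum $\bigoplus B_i$ of finitely generated modules, each with a single associated prime, of transcendence degree $\kappa_i\leq\kappa$.

Take a free abelian group with basis $x_1,\ldots,x_\kappa,s$, and let $Q_1$ be its product with $Q$. Consider the modules
$$B_i[x_1^{\pm1},\ldots,x_{\kappa-\kappa_i}^{\pm1}],\qquad \Z Q_0,\qquad \Z[x_1^{\pm1},\ldots,x_\kappa^{\pm1}].$$
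Each is torsion-free or of finite exponent. In those which are torsion-free, invert 2 and let $s$ act as multiplication by 2. All actions of generators not yet specified are trivial. The direct sum $M$ of these modules is a finitely generated $\Z Q_1$-module containing $B$, and all its associated primes have transcendence degree $\kappa$.

Next we use the localization of Baumslag and Remeslennikov. Let $\mathcal T$ consist of a basis of $Q_0$, the $x_j$ and $s$. Put $P(t)=1+t+\cdots+t^{\ell-1}$, where $\ell$ is a prime. A finitely generated field has finitely many roots of unity, so for large $\ell$ no $P(t)$ with $t\in\mathcal T$ lies in an associated prime of $M$. Let $\hat B\supseteq M$ be the localization at these elements. Let $\hat Q$ be the product of $Q_1$ with a free abelian group on generators $t'$, for $t\in\mathcal T$, where $t'$ acts as $P(t)$. Then $\Gamma$ embeds in the finitely generated metabelian group $\hat G=\hat Q\ltimes\hat B$.

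It suffices to check the hypotheses of Theorem \ref{main1} for the subgroup of finite index obtained by omitting $Q_{\rm tor}$. Condition i) holds by construction. Condition ii) holds because a non-zero integer multiple of $s-2$ kills $\hat B$. An element acting unipotently acts as 1 on the last two summands, which are domains. By unique factorization it involves neither $t$ nor $t'$ for $t\neq s$. As $s$ and $s'$ act there as $2$ and $2^\ell-1$, the element is trivial. This proves iii).

For finite presentability, let $\chi$ be a non-zero character. It is non-zero on some $\langle t,t'\rangle$. The Newton polygon of $t'-P(t)\in\Ann(\hat B)$ is a triangle, with coefficients $\pm1$ at its vertices. Either the minimum or the maximum of $\chi$ on this triangle is attained at just one vertex. Dividing the relation by the corresponding term gives the element $\lambda$ required for tameness.

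Finally, suppose that $\Gamma$ is as in the second sentence of the theorem. Choose coordinates on $B\otimes\Q$. The main estimate of \cite{CMP} says that the length of $b\in B$ in $\Gamma$ is bounded above and below by affine functions of $\ln(\mu_E(b)+1)$. Here $\mu_E(b)$ is the sum, over the coordinates of $b$, of the absolute value of the product of numerator and denominator in lowest terms.

Take for the $B_i$ the projections of $B$ to the primary components of $B\otimes\Q$. Let $\hat Q$ act on $B\otimes\Q$, extending the action of $Q$, with $x_j$ acting as 1, $s$ as 2 and $t'$ as the invertible matrix $P(t)$. Setting $x_j=1$ and killing the last two summands gives a $\hat Q$-equivariant map $\hat B\to B\otimes\Q$ which is the identity on $B$. So if $b\in B$ has length $n$ in $\hat G$, then $\ln(\mu_E(b)+1)=O(n)$, and $b$ has length $O(n)$ in $\Gamma$. If $(b,q)\in\Gamma$ has length $n$ in $\hat G$, then $q$ has length $O(n)$ in $Q$, and hence $b$ has length $O(n)$ in $\hat G$. Therefore $\Gamma$ is undistorted.
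\hfill$\square$

\begin{remark}\label{sharp}
The following examples show the role of the hypotheses in Theorem \ref{main1}. Its conclusion forces $\QI(G)$ to be countable.
\begin{itemize}
\item[a)] The group $(\Z/60)\wr\Z^2$ satisfies i), ii) and iii), but is not finitely presented. It has a Cayley graph in common with $A_5\wr\Z^2$, which is not virtually solvable. This construction is due to Dyubina \cite{Dyubina}.
\item[b)] The groups $BS(1,n)$, $n\geq2$, and $\Z^2\ltimes\F_p[x^{\pm1},(1+x)^{-1}]$ satisfy all the hypotheses, except that $\kappa=0$ and $\kappa=1$ respectively. Their quasi-isometry groups are uncountable. For the first see \cite{FM1}. The second has a horocyclic product of three trees as a Cayley graph \cite{BNW}, and height preserving automorphisms of the trees act on it.
\item[c)] If $G$ satisfies the hypotheses, then $G\times\Z$ satisfies all but iii), and its quasi-isometry group contains $\QI(\Z)$.
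\item[d)] Let $Q\ltimes R$ be the first example of the introduction. Let $Q\times Q$ act on $R\oplus(R\otimes R)$, acting on $R$ through the first factor. All the hypotheses hold, except that the transcendence degrees are 2 and 4. For any linear form $\xi:R\to\F_p$, the map $(a,b)\mapsto(a+(1\otimes\xi)b,\,b)$, together with the identity of $Q\times Q$, is a quasi-isometry. These uncountably many maps permute the leaves in different ways.
\end{itemize}
\end{remark}

\end{document}
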